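\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\work}{\operatorname{work}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\T}[1]{#1^\mathsf{T}}
\newcommand{\norm}[1]{\|#1\|_2}
\newcommand{\frnorm}[1]{\|#1\|_{\mathsf F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
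\newcommand{\calT}{\mathcal{T}}

\title{Tight Time Bounds for Oblivious Subspace Embeddings\\ Computed by Linear Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sparse oblivious subspace embeddings are limited by a lower bound of Nelson and Nguyen (ICALP, 2014). That bound applies to a single sparse matrix, whereas fast constructions such as that of Chepurko, Clarkson, Kacham, and Woodruff (SODA, 2022) compose several maps. With compositions, an $n\times k$ matrix $A$ can be embedded with constant distortion in time $O(\gamma^{-1}\nnz(A)+k^{2+\gamma})$.

We show that no composition improves this trade-off. If an oblivious subspace embedding with constant distortion is applied by a linear circuit with work $a\cdot\nnz(A)+k^{2+\gamma}$, then $a=\Omega(1/\gamma)$ for all $\gamma\ge\log\log k/\log k$. The circuit is drawn independently of $A$. It may have any depth and any real coefficients, it may mix the columns of $A$, and it pays only for wires that carry a nonzero value. In particular, such circuits cannot achieve work $O(\nnz(A))+k^{2+o(1)}$. Our bound also has the optimal dependence on the failure probability.

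The main tool is a structure theorem for sparse linear combinations of arbitrary real vectors, which holds regardless of how much cancellation occurs. As a second application, every $N\times N$ Hadamard matrix has rank-$r$ rigidity $\Omega\big(\frac{N^2}{r}\cdot\frac{\log(N/r)}{\log\log(N/r)}\big)$ over the reals, for $\log^3N\le r\le N/C$.
\end{abstract}

\section{Introduction}
We determine the best trade-off between the leading term and the additive term in the cost of applying an oblivious subspace embedding by a linear circuit.

A sketch $SA$ of an $n\times k$ matrix $A$ has at least $k^2$ entries, so the natural goal is to compute it in time $O(\nnz(A))+k^{2+o(1)}$. Here $\nnz(A)$ counts the nonzero entries of $A$. One sparse matrix $S$ does not reach this goal: Nelson and Nguyen \cite{NN14} showed that with $k^{1+\gamma}$ rows it needs $\Omega(1/\gamma)$ nonzero entries per column. However, a fast sketch need not be sparse. Chepurko, Clarkson, Kacham, and Woodruff \cite{CCKW22} placed an explicit flattening map between sparse matrices, and in this way removed logarithmic factors that no known sparse matrix could remove. Chenakkod, Derezi\'nski, Dong, and Rudelson \cite{CDDR24} then gave a composition with $O(k)$ rows and constant distortion. Both have a running time of the form $O(\gamma^{-1}\nnz(A)+k^{2+\gamma+o(1)})$.

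This leaves the question of whether a cleverer composition can also remove the factor $\gamma^{-1}$. Our main result says that at constant distortion it cannot:

\begin{theorem}[Lower Bound for Fast Subspace Embeddings, informal Theorem~\ref{thm:main}]\label{thm:intro-main}
Let $n\ge 10k^2$ and $\gamma\ge\log\log k/\log k$. Suppose that a random linear circuit computes $\bS A$, where $\bS$ is an oblivious subspace embedding with constant distortion and at most $k^{1+\gamma}$ rows. If for every $A\in\R^{n\times k}$ the expected number of wires that carry a nonzero value is at most
\begin{equation*}
a\cdot\nnz(A)+k^{2+\gamma},
\end{equation*}
where $a\ge1$, then $a=\Omega(1/\gamma)$.
\end{theorem}

The model contains every product of sparse matrices, fast Fourier or Hadamard transforms, flattening maps and dense matrices, applied to $A$ in the usual way. It also allows the columns of $A$ to be processed together, as in fast matrix multiplication. We make no assumption on the size or the precision of the coefficients. This is the main difficulty, since a circuit can form huge intermediate values that later cancel almost exactly.

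The following special case already extends the bound of \cite{NN14}, at constant distortion, from sparse matrices to sparse matrices followed by anything linear.

\begin{theorem}[Free Post-Processing, informal Corollary~\ref{cor:two-stage}]
Suppose $\bS_2\bS_1$ is an oblivious subspace embedding with constant distortion, where $\bS_1$ has $m$ rows and $s$ nonzero entries per column, and $\bS_2$ is an arbitrary matrix that may depend on $\bS_1$. Then
\begin{equation*}
s=\Omega\left(\frac{\log k}{\log (m/k)+\log\log k}\right).
\end{equation*}
\end{theorem}

We note that linear independence alone cannot prove such a bound. The rank-preserving sketches of Cheung, Kwok, and Lau \cite{CKL13} have $O(k)$ rows and $O(1)$ nonzero entries per column. So preserving norms is strictly more expensive than preserving rank, even when linear post-processing is free.

Finally, the same technique gives a new rigidity bound for Hadamard matrices.

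\begin{theorem}[Rigidity, informal Theorem~\ref{thm:rigidity}]
Let $H$ be any $N\times N$ Hadamard matrix and let $\log^3N\le r\le N/C$ for a large enough constant $C$. To reduce the rank of $H$ over the reals to $r$, one must change $\Omega\big(\frac{N^2}{r}\cdot\frac{\log(N/r)}{\log\log(N/r)}\big)$ entries.
\end{theorem}

To our knowledge, the best earlier bound for general Hadamard matrices is $\Omega(N^2/r)$ \cite{KR98,dW06}.

The table lists the optimal cost per nonzero entry for embeddings with constant distortion and $O(k)$ rows. The failure probability is $1/10$ in the first two rows and $\delta$ in the third. The upper bounds follow from \cite{Cohen16,CDDR24} (see Corollary~\ref{cor:tight}), and the lower bounds are new.
\begin{center}
\begin{tabular}{l l}\hline
Additive term & Optimal factor in front of $\nnz(A)$\\ \hline
$k^{2+\gamma}$, for constant $0<\gamma\le 1$ & $\Theta(1/\gamma)$\\
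$k^2\log^{c}k$, for constant $c\ge 11$ & $\Theta(\log k/\log\log k)$\\
$Kk^2$, for $K\ge C\log^{10}(k/\delta)$ & $\Theta(1+\log(k/\delta)/\log K)$\\ \hline
\end{tabular}
\end{center}

These are not lower bounds for all algorithms. They do not apply when the sketch depends on $A$, or when the circuit is chosen after seeing where the nonzero entries of $A$ lie. They become trivial at distortion $\sqrt{\log k}$, and for distortion $1+\varepsilon$ we do not recover the extra factor $1/\varepsilon$ known for single sparse matrices.

\section{Related Work}

\paragraph{Subspace Embeddings.}
Clarkson and Woodruff \cite{CW13} gave the first embeddings that run in input sparsity time. The trade-off between rows and sparsity was developed in \cite{NN13,Cohen16}. The works \cite{CCKW22,CSWZ23,CDDR24} brought the number of rows down to $O(k)$, with \cite{CSWZ23} using a non-oblivious sketch. Heidary \cite{Heidary26} recently proved the conjecture of \cite{NN13} that $O(k/\varepsilon^2)$ rows and $O(\log(k)/\varepsilon)$ nonzero entries per column suffice.

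\paragraph{Lower Bounds.}
The closest earlier result is the $\Omega(1/\gamma)$ sparsity bound of Nelson and Nguyen \cite{NN14}. We use their hard instance, and our last step is their balls-and-bins argument. Their proof starts from the fact that a sparse unit vector has a large coordinate, which has no direct analogue once a second map is applied. Larsen, Nelson, and Nguyen \cite{LNN15} proved update time lower bounds for nonadaptive streaming algorithms, for problems such as moment estimation. Alman and Yu \cite{AY20} showed that adaptive algorithms can circumvent those bounds. So our assumption that the circuit is independent of $A$ should be regarded as a real restriction.

\paragraph{Matrix Scaling.}
The use of scaling to handle coefficients of arbitrary size goes back to Forster \cite{Forster02} and to the rank bounds for design matrices of Barak, Dvir, Wigderson, and Yehudayoff \cite{BDWY11}, extended to block entries in \cite{DGOS18}. Lemma~\ref{lma:scaling} follows their plan: scale, and then bound the off-diagonal part of a Gram matrix in Frobenius norm. We need most rows to keep nearly their original weight, as in the reweighting lemma of Cohen et al.\ \cite{CLMMPS15}, and we use a potential familiar from robust covariance estimation \cite{Maronna76}. Bounds for design matrices assume that any two columns have few nonzero positions in common. Lemma~\ref{lma:merging} lets us do without this assumption.

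\paragraph{Rigidity.}
Bounds of the form $\Omega((N^2/r)\log(N/r))$ are classical for matrices obtained from good codes and for totally regular matrices \cite{Friedman93,SSS97}. Those proofs need submatrices of large rank, which Hadamard matrices need not have. There are recent results specific to the Walsh--Hadamard matrix \cite{Alman26,WH26}, and we do not claim to improve on them. Our bound applies to every Hadamard matrix.

\section{Preliminaries}

\paragraph{Computational Model}
A \emph{linear circuit} $C$ is a directed acyclic graph with one input node for each entry of $A\in\R^{n\times k}$. Every other node is a \emph{gate}, whose value is a fixed real linear combination of the values of its predecessors. Fan-in, fan-out, depth and coefficients are unrestricted. The circuit \emph{applies} $S\in\R^{m\times n}$ if $mk$ designated gates, the outputs, hold the entries of $SA$ for every $A$. We define
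\begin{equation*}
\work(C,A)=\text{the number of wires that leave a node whose value on $A$ is nonzero}.
\end{equation*}
For example, a matrix with $s$ nonzero entries per column is applied with work $s\cdot\nnz(A)$. There is no charge for generating or storing the circuit, or for finding the nonzero values.

We write $[n]=\{1,\ldots,n\}$, and $e_j$ for a standard basis vector. Logarithms are natural. Random matrices and circuits appear in bold. We view $\R^{m\times k}$ as a Euclidean space with the Frobenius norm $\frnorm{\cdot}$.

\begin{Definition}[Oblivious Subspace Embedding]
A random matrix $\bS$ with $n$ columns is a \emph{$(k,\kappa,\delta)$-embedding} if for each $A\in\R^{n\times k}$, with probability $\ge1-\delta$, all vectors $y\in\R^k$ satisfy
\begin{equation*}
\norm{Ay}\le\norm{\bS Ay}\le\kappa\norm{Ay}.
\end{equation*}
\end{Definition}

In all statements about embeddings we assume
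\begin{equation}\label{eq:range}
k\ge10,\qquad \kappa\ge1,\qquad e^{-k}\le\delta\le 1/10,\qquad n\ge k^2/\delta,
\end{equation}
and we write $\lambda=\log(k/\delta)$. The next lemma is used only for the matching upper bound.

\begin{lemma}[Known constructions of sparse embeddings]\label{lma:known}
\leavevmode
\begin{itemize}
\item For every $B>2$, there is a $(k,2,\delta/2)$-embedding with $O(Bk\lambda)$ rows and $O(1+\lambda/\log B)$ nonzero entries per column \cite{Cohen16}.
\item There is a $(k,2,\delta/2)$-embedding with $O(k+\lambda)=O(k)$ rows and $O(\lambda^4)$ nonzero entries per column \cite{CDDR24}.
\end{itemize}
\end{lemma}

We also need a version of the balls-and-bins bound of \cite{NN14}. It is proved in Appendix~\ref{apx:bins}.

\begin{lemma}[Balls and Bins]\label{lma:bins}
Let $\Phi\ge1$ and $0<\beta\le1$. Throw $k$ independent and identically distributed balls, each of which lands in one of at most $\Phi k$ bins with probability $\ge\beta$, and is lost otherwise. For each $\ell\in[k]$, some bin receives at least $\ell$ balls with probability at least
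\begin{equation*}
1-\exp\left(-\frac k2\Big(\frac{\beta}{2\Phi\ell}\Big)^{\ell}\right).
\end{equation*}
\end{lemma}

\section{Technical Overview}
Consider first a matrix $S$ with $k^{1+\gamma}$ rows whose columns are $s$-sparse unit vectors. Each column has squared inner product at least $1/s$ with one of $k^{1+\gamma}$ coordinate vectors. Among $k$ random columns, about $1/\gamma$ choose the same coordinate vector. These columns have squared operator norm $\Omega(1/(\gamma s))$, and so $s=\Omega(1/\gamma)$. This is the argument of \cite{NN14}.

For a circuit, we first show that the image of a typical entry of $A$ is a combination of $O(a)$ vectors from a dictionary of about $k^{2+\gamma}$ vectors. But the dictionary vectors are now arbitrary, and a combination of them can be almost orthogonal to each of its terms. For instance, let $v_j=Zv_0+e_1+\cdots+e_j$, where $Z$ is huge and $v_0$ is a unit vector orthogonal to all $e_i$. Then $e_j=v_j-v_{j-1}$ is nearly orthogonal to every $v_i$. Here the useful directions lie in the spans of the \emph{pairs} $\{v_{j-1},v_j\}$, and there are few such pairs. We show that something similar is always true.

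\paragraph{Merging.}
We partition the terms of each combination into blocks. Starting from singletons, we merge two blocks whenever they occur together much more often than their separate frequencies would suggest. A merged block is then itself frequent. Hence the number of distinct blocks of size $h$ is only $k^{2+O(h\gamma)}$, although there are about $k^{(2+\gamma)h}$ sets of that size.

\paragraph{Ruling Out Cancellation.}
When the merging stops, no two blocks occur together too often. We show that different blocks then cannot cancel each other, except inside one subspace of small dimension. To do this for coefficients of any size, we choose a new inner product on the span of each block, and give a lower weight to the few combinations that remain very long.

\paragraph{Collisions.}
An embedding cannot keep much of its mass in a subspace of small dimension. It follows that many combinations have squared correlation $\Omega(h/a)$ with a subspace of dimension at most $h$, determined by one of their blocks of size $h$. Fixing a direction in that subspace costs only a factor $5^h$. Among $k$ random columns of $S$, about $1/(h\gamma)$ then point along the same direction. The block size cancels, and the squared distortion is $\Omega(1/(\gamma a))$.

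\section{Finding the Popular Directions}\label{sec:structure}
In this section, $x$ is drawn uniformly from a finite set $\Omega$, and all probabilities and expectations are over $x$. We prove the following theorem.

\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $(z_x)_{x\in\Omega}$ be unit vectors in a finite-dimensional Euclidean space $\calH$, and let $D>0$ be such that $\E\ip{g}{z_x}^2\le\norm{g}^2/D$ for all $g\in\calH$. Suppose there are vectors $v_1,\ldots,v_M\in\calH$, a subspace $W$ of dimension at most $D/16$, an integer $s\ge1$, and sets $\Gamma(x)\subseteq[M]$ of size at most $s$ with
\begin{equation*}
z_x\in W+\spn\{v_w\,|\,w\in\Gamma(x)\}\qquad\text{for all $x\in\Omega$}.
\end{equation*}
Then there are $h\in[s]$ and a set $\calN$ of at most $D\cdot\big((6s)^{10}M/D\big)^h$ unit vectors such that
\begin{equation*}
\Pr\left[\ip{z_x}{v}^2\ge\frac{h}{20s}\text{ for some $v\in\calN$}\right]\ge\frac1{14s^2}.
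\end{equation*}
\end{theorem}

The first step depends only on the sets $\Gamma(x)$. Given a partition $\pi(x)$ of each $\Gamma(x)$ into nonempty \emph{blocks}, and distinct sets $T,T'\subseteq[M]$, write
\begin{equation*}
q(T,T')=\Pr[T\in\pi(x)\text{ and }T'\in\pi(x)].
\end{equation*}

\begin{lemma}[Merging]\label{lma:merging}
For every $R>0$ there are partitions $\pi(x)$, weights $\mu(T)\ge0$ for $T\subseteq[M]$, and a set $G\subseteq\Omega$ with $\Pr[G]\ge7/8$ such that
\begin{enumerate}
\item $\sum_T\mu(T)\le9s^3$;
\item $R\mu(T)\ge(R/(16M))^{|T|}$ for all $x\in G$ and $T\in\pi(x)$;
\item $q(T,T')\le R\mu(T)\mu(T')$ for all $x\in G$ and distinct $T,T'\in\pi(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p_w=\Pr[w\in\Gamma(x)]$. Start with the partitions into singletons, with $\mu(\{w\})=p_w$, and with $\mu(T)=0$ for all other $T$. The total weight is at most $s$.

We proceed in rounds. In each round, $q$ and $\mu$ refer to their values at the start of the round. Call a pair $\{T,T'\}$ \emph{tied} if $q(T,T')>R\mu(T)\mu(T')$. If $\pi(x)$ contains a tied pair with probability at most $1/16$, stop. Otherwise, do the following.
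\begin{itemize}
\item For each $x$ such that $\pi(x)$ contains a tied pair, replace one such pair by its union.
\item For each unordered pair $\{T,T'\}$, add $q(T,T')$ to the weight of $T\cup T'$.
\end{itemize}
Each completed round decreases $\E|\pi(x)|$ by more than $1/16$, so there are at most $16s$ such rounds. Each adds at most $\binom s2$ to the total weight. So the final total weight is at most $s+8s^3\le9s^3$.

We claim that at all times, each block $T$ of each partition satisfies
\begin{equation}\label{eq:invariant}
R\mu(T)\ge\prod_{w\in T}Rp_w.
\end{equation}
This holds at the start, and weights never decrease. When a tied pair is merged, $R$ times the new weight of $T\cup T'$ is at least $Rq(T,T')>R\mu(T)\cdot R\mu(T')$. Thus \eqref{eq:invariant} passes to the union.

Let $G$ be the set of $x$ for which the final partition contains no tied pair and $p_w\ge1/(16M)$ for all $w\in\Gamma(x)$. Each of these two conditions fails with probability at most $1/16$, the second by a union bound over $w$. Item 2 follows from \eqref{eq:invariant}, and item 3 holds by the choice of $G$.
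\end{proof}

Fix the objects given by Lemma~\ref{lma:merging}. Let $\calT=\bigcup_{x\in G}\pi(x)$, and for $T\in\calT$ let $V_T=\spn\{v_w\,|\,w\in T\}$. The next lemma shows that vectors taken from different blocks can cancel in only a few directions.

\begin{lemma}[Scaling]\label{lma:scaling}
Let $L=144s^4$ and $\xi>0$. For $x\in G$ and $T\in\pi(x)$, let $u_{x,T}\in V_T$ be arbitrary, and put $u_{x,T}=0$ in all other cases. There are weights $\omega_x\in[0,1]$, zero outside $G$, with $\E\,\omega_x\ge13/16$, and a subspace $U\subseteq\calH$ of codimension at most $L^2Rs^2$, such that for all $g\in U$,
\begin{equation*}
\E\Big[\omega_x\sum_{T}\ip{g}{u_{x,T}}^2\Big]\le2\,\E\Big[\omega_x\Big\langle g,\sum_Tu_{x,T}\Big\rangle^2\Big]+9s^3\xi\norm{g}^2.
\end{equation*}
\end{lemma}
\begin{proof}
For a family $Q=(Q_T)_{T\in\calT}$ of positive definite operators on the spaces $V_T$, put $t_{x,T}=\ip{u_{x,T}}{Q_Tu_{x,T}}$ and $t_x=\sum_Tt_{x,T}$. Consider the potential
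\begin{equation*}
\E\big[L\log(1+t_x/L)\big]+\sum_{T\in\calT}\mu(T)\big(\xi\tr Q_T-\log\det Q_T\big).
\end{equation*}
The first term is nonnegative, and $\mu(T)>0$ for $T\in\calT$ by item 2 of Lemma~\ref{lma:merging}. The function $y\mapsto\xi y-\log y$ is bounded below and tends to infinity at $0$ and at $\infty$. So the potential attains its minimum. Fix a minimizer, and define $\omega_x=1/(1+t_x/L)$ for $x\in G$ and $\omega_x=0$ otherwise. Setting the gradient to zero gives, as operators on $V_T$,
\begin{equation}\label{eq:stationary}
\mu(T)Q_T^{-1}=\E\big[\omega_xu_{x,T}\T{u_{x,T}}\big]+\xi\mu(T)I.
\end{equation}
Multiplying by $Q_T$, taking traces and summing over $T$, we get $\E[\omega_xt_x]\le\sum_T\mu(T)\dim V_T\le9s^4$. For $x\in G$ we have $1-\omega_x=\omega_xt_x/L$. Therefore
\begin{equation*}
\E\,\omega_x\ge\frac78-\frac{9s^4}{L}=\frac{13}{16},\qquad\text{and}\qquad\omega_xt_x\le L\text{ for all $x$}.
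\end{equation*}

We now work in the external direct sum $\bigoplus_{T\in\calT}V_T$. Let $P_T$ be the orthogonal projection of $\calH$ onto $V_T$, and define
\begin{equation*}
a_{x,T}=\mu(T)^{-1/2}Q_T^{1/2}u_{x,T},\qquad f(g)=\big(\mu(T)^{1/2}Q_T^{-1/2}P_Tg\big)_{T\in\calT}.
\end{equation*}
Then $\ip{f(g)_T}{a_{x,T}}=\ip{g}{u_{x,T}}$. Let $B$ be the symmetric block matrix with zero diagonal blocks and with $B_{T,T'}=\E[\omega_xa_{x,T}\T{a_{x,T'}}]$ for $T\ne T'$. As $\omega_x\sqrt{t_{x,T}t_{x,T'}}\le\omega_xt_x/2\le L/2$, the triangle inequality gives
\begin{equation*}
\frnorm{B_{T,T'}}\le\frac{L\,q(T,T')}{2\sqrt{\mu(T)\mu(T')}}.
\end{equation*}
This block is zero unless $T,T'\in\pi(x)$ for some $x\in G$, and in that case item 3 of Lemma~\ref{lma:merging} applies. Thus,
\begin{equation*}
\frnorm{B}^2\le\frac{L^2R}{4}\sum_{T\ne T'}q(T,T')\le\frac{L^2Rs^2}{4}.
\end{equation*}
So $B$ has at most $L^2Rs^2$ eigenvalues below $-1/2$. Let $U$ be the space of all $g$ such that $f(g)$ is orthogonal to the corresponding eigenvectors. Since $f$ is linear, $U$ has the claimed codimension.

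Let $\Delta(g)=\E[\omega_x\sum_T\ip{g}{u_{x,T}}^2]$. By \eqref{eq:stationary},
\begin{equation*}
\norm{f(g)}^2=\Delta(g)+\xi\sum_T\mu(T)\norm{P_Tg}^2\le\Delta(g)+9s^3\xi\norm{g}^2.
\end{equation*}
For $g\in U$, expanding the square gives
\begin{equation*}
\E\Big[\omega_x\Big\langle g,\sum_Tu_{x,T}\Big\rangle^2\Big]=\Delta(g)+\ip{f(g)}{Bf(g)}\ge\Delta(g)-\frac12\norm{f(g)}^2.
\end{equation*}
The last two displays together prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Apply Lemma~\ref{lma:merging} with
\begin{equation*}
R=\frac{D}{16L^2s^2}=\frac{D}{331776\,s^{10}}.
\end{equation*}
For $x\in G$, choose $u_{x,T}\in V_T$ with $z_x-\sum_{T\in\pi(x)}u_{x,T}\in W$. Apply Lemma~\ref{lma:scaling} with $\xi=1/(9s^3\dim\calH)$. Let $\Pi$ be the orthogonal projection onto $U\cap W^\perp$, a subspace of codimension at most $D/8$. Then $\Pi z_x=\sum_T\Pi u_{x,T}$ for $x\in G$. Summing the inequality of Lemma~\ref{lma:scaling} over an orthonormal basis of $U\cap W^\perp$ gives
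\begin{equation}\label{eq:no-cancel}
\E\Big[\omega_x\sum_T\norm{\Pi u_{x,T}}^2\Big]\le3.
\end{equation}
The hypothesis on $D$ implies $\E\norm{(I-\Pi)z_x}^2\le1/8$, and so $\E[\omega_x\norm{\Pi z_x}^2]\ge13/16-1/8=11/16$.

For $x\in G$ and $T\in\pi(x)$, let $\alpha_{x,T}\in[0,1]$ be the length of the projection of $z_x$ onto the subspace $\Pi V_T$. Put $\alpha_{x,T}=0$ in all other cases. For $x\in G$,
\begin{equation*}
\norm{\Pi z_x}^2=\sum_T\ip{z_x}{\Pi u_{x,T}}\le\sum_T\alpha_{x,T}\norm{\Pi u_{x,T}}.
\end{equation*}
By the Cauchy--Schwarz inequality and \eqref{eq:no-cancel},
\begin{equation*}
\E\sum_T\alpha_{x,T}^2\ge\frac13\Big(\frac{11}{16}\Big)^2\ge\frac17.
\end{equation*}
Call a block $T\in\pi(x)$ \emph{large} for $x$ if $\alpha_{x,T}^2\ge|T|/(14s)$. The block sizes add up to at most $s$, so the blocks that are not large contribute at most $1/14$ to the sum. The large blocks contribute at most $s$. Hence $x$ has a large block with probability $\ge1/(14s)$. So there is an $h\in[s]$ such that $x$ has a large block of size $h$ with probability $\ge1/(14s^2)$.

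By items 1 and 2 of Lemma~\ref{lma:merging}, the number of sets of size $h$ in $\calT$ is at most $9s^3R(16M/R)^h\le D(16M/R)^h$. For each such $T$, take a $1/2$-net of the unit sphere of $\Pi V_T$ with at most $5^h$ points, and let $\calN$ be the union of these nets. Then
\begin{equation*}
|\calN|\le D(80M/R)^h\le D\big((6s)^{10}M/D\big)^h.
\end{equation*}
Unit vectors at distance at most $1/2$ have inner product at least $7/8$. So if $T$ has size $h$ and is large for $x$, then some $v\in\calN$ satisfies $\ip{z_x}{v}^2\ge(7/8)^2\alpha_{x,T}^2\ge h/(20s)$.
\end{proof}

\section{Lower Bound for Fast Subspace Embeddings}

\begin{Definition}[Dictionary]
A matrix $S\in\R^{m\times n}$ has an \emph{$(M,\sigma)$-dictionary} if there are at most $M$ matrices $v_w\in\R^{m\times k}$ and index sets $\Gamma(j,c)$, for $(j,c)\in[n]\times[k]$, of average size at most $\sigma$, such that
\begin{equation*}
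Se_j\T{e_c}\in\spn\{v_w\,|\,w\in\Gamma(j,c)\}\qquad\text{for all $(j,c)$}.
\end{equation*}
\end{Definition}

We first show that a circuit that is cheap on random sparse inputs yields a dictionary. For $0<\tau\le1$, let $\bA_\tau$ be an $n\times k$ matrix with independent entries, each of which is a standard Gaussian with probability $\tau$ and zero otherwise.

\begin{lemma}\label{lma:circuit}
Suppose the circuit $C$ applies $S\in\R^{m\times n}$ and $\E[\work(C,\bA_\tau)]\le t$. Then $S$ has a $(2t+mk,\ 2t/(\tau nk))$-dictionary.
\end{lemma}
\begin{proof}
Each node $u$ computes a linear form in the entries of $A$. Let $d_u$ be the number of its nonzero coefficients. The value of $u$ on $\bA_\tau$ is nonzero with probability
\begin{equation*}
1-(1-\tau)^{d_u}\ge\tfrac12\min(1,\tau d_u).
\end{equation*}
Call a gate $u$ a \emph{hub} if it is an output or if $\tau d_u\ge1$. A gate with a nonzero value has an incoming wire that is counted in the work. So there are at most $2t+mk$ hubs. Every other node, including every input node, has $\tau d_u\le1$. Therefore
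\begin{equation}\label{eq:light}
\sum_{\substack{\text{wires }u\to u'\\ u\text{ not a hub}}}d_u\le\frac{2t}{\tau}.
\end{equation}

For a hub $w$, let $y_w(A)$ be the total contribution to $w$ of those incoming wires that do not start at a hub. By induction along a topological order, the value of each hub is a fixed linear combination of the forms $y_w$. The outputs are hubs, so there are fixed matrices $v_w$ with $SA=\sum_wy_w(A)v_w$ for all $A$.

Let $\Gamma(j,c)=\{w\,|\,y_w(e_j\T{e_c})\ne0\}$. If $w\in\Gamma(j,c)$, then some wire enters $w$ from a non-hub whose linear form involves the entry $(j,c)$. Thus $\sum_{j,c}|\Gamma(j,c)|\le2t/\tau$ by \eqref{eq:light}.
\end{proof}

The hard input is $\bU=[e_{\bj_1},\ldots,e_{\bj_k}]$, where $\bj_1,\ldots,\bj_k$ are independent and uniform in $[n]$. For a fixed matrix $S$, let $\calE$ be the event that $\norm{y}\le\norm{S\bU y}\le\kappa\norm{y}$ for all $y\in\R^k$. We say that $S$ is \emph{reliable} if $\Pr_{\bU}[\calE]\ge1-3\delta$.

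\begin{lemma}\label{lma:reliable}
A $(k,\kappa,\delta)$-embedding $\bS$ is reliable with probability $\ge1/2$.
\end{lemma}
\begin{proof}
The indices $\bj_i$ are distinct except with probability $k^2/(2n)\le\delta/2$, and then $\bU$ has orthonormal columns. So $\calE$ fails with probability at most $3\delta/2$ over $\bS$ and $\bU$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lma:core}
Let $a,K\ge1$. If a reliable matrix $S$ has a $(17aKk^2,16a)$-dictionary, then
\begin{equation}\label{eq:bound}
a\ge\frac{\lambda}{3\cdot10^5\,\kappa^2\log(K\lambda)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $s=\lceil160a\rceil\le161a$. We show that $\kappa^2s\ge\lambda/(1760\log(K\lambda))$, which implies \eqref{eq:bound}. As $\log(K\lambda)\ge1$, we may assume that
\begin{equation}\label{eq:small}
\kappa^2s<\lambda/80.
\end{equation}

We first check the hypotheses of Theorem~\ref{thm:structure}. Write $S_j=Se_j$ and $\phi_j=\Pr[\calE\,|\,\bj_1=j]$. Call $j$ \emph{good} if $\phi_j\ge1/2$. Since $\calE$ fails with probability at most $0.3$, at least a $0.4$ fraction of the indices are good. A good index has $\norm{S_j}\ge1$. On the event $\calE$ we have $\sum_iS_{\bj_i}\T{S_{\bj_i}}\preceq\kappa^2I$, and $\calE$ is symmetric in the indices $\bj_i$. Therefore
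\begin{equation}\label{eq:spread}
\frac1n\sum_{j\text{ good}}S_j\T{S_j}\preceq\frac2n\sum_j\phi_jS_j\T{S_j}=\frac2k\,\E\Big[\mathbf 1_{\calE}\sum_{i=1}^kS_{\bj_i}\T{S_{\bj_i}}\Big]\preceq\frac{2\kappa^2}{k}I.
\end{equation}
Let $\Omega$ be the set of pairs $(j,c)$ with $j$ good and $|\Gamma(j,c)|\le s$. By Markov's inequality, $|\Omega|\ge0.3nk$. For $x=(j,c)\in\Omega$, let $z_x=S_j\T{e_c}/\norm{S_j}$. Applying \eqref{eq:spread} to each column of a matrix $g$ gives
\begin{equation*}
\E_{x\in\Omega}\ip{g}{z_x}^2\le\frac{1}{0.3k}\cdot\frac{2\kappa^2}{k}\frnorm{g}^2\le\frac{7\kappa^2}{k^2}\frnorm{g}^2.
\end{equation*}
So Theorem~\ref{thm:structure} applies with $D=k^2/(7\kappa^2)$, $W=\{0\}$ and $M/D\le119aK\kappa^2\le sK\kappa^2$. Let $h$ and $\calN$ be as in its conclusion, and put
\begin{equation*}
\Lambda=(6s)^{10}sK\kappa^2,\qquad\theta=\frac h{20s},\qquad\beta=\frac1{100s^2}.
\end{equation*}
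Then $|\calN|\le k^2\Lambda^h/7$. Call $(j,c)\in\Omega$ \emph{covered} if $\ip{z_{(j,c)}}{v}^2\ge\theta$ for some $v\in\calN$. The number of covered pairs is at least $0.3nk/(14s^2)\ge2\beta nk$.

Next we pass to a single column. For $c\in[k]$, let
\begin{equation*}
\calN_c=\big\{ve_c/\norm{ve_c}\ \big|\ v\in\calN,\ \norm{ve_c}^2\ge\theta\big\}.
\end{equation*}
If $(j,c)$ is covered through $v$, then $\theta\le\norm{ve_c}^2\le1$. As $\norm{S_j}\ge1$, we get $\ip{S_j}{u}^2\ge\theta$ for some $u\in\calN_c$. Each $v\in\calN$ contributes to at most $1/\theta\le20s$ of the sets $\calN_c$, so $\sum_c|\calN_c|\le3sk^2\Lambda^h$. At least $\beta k$ values of $c$ belong to at least $\beta n$ covered pairs. One of these values satisfies
\begin{equation*}
|\calN_c|\le\Phi k,\qquad\text{where }\Phi=300s^3\Lambda^h.
\end{equation*}
Fix this $c$. Regard $\calN_c$ as a set of bins, and send each $j$ with $(j,c)$ covered to one bin $u$ with $\ip{S_j}{u}^2\ge\theta$.

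Finally we count collisions. Let $\ell=\lfloor\kappa^2/\theta\rfloor+1\le40\kappa^2s/h$. By \eqref{eq:small} and \eqref{eq:range}, $\ell\le\lambda/2\le k$. If $\ell$ of the indices $\bj_1,\ldots,\bj_k$ go to the same bin $u$, then $\norm{\T{(S\bU)}u}^2\ge\ell\theta>\kappa^2$, and $\calE$ fails. This has probability at most $3\delta<1-e^{-5\delta}$. So Lemma~\ref{lma:bins} gives
\begin{equation*}
\Big(\frac{2\Phi\ell}{\beta}\Big)^{\ell}>\frac{k}{10\delta}\ge e^{\lambda/2},
\end{equation*}
where we used $k/\delta\ge100$. Now $2\Phi\ell/\beta\le2.4\cdot10^6s^6\kappa^2\Lambda^h\le\Lambda^{2h}$, and $\Lambda\le(6\kappa^2s)^{11}K\le(K\lambda)^{11}$ by \eqref{eq:small}. Taking logarithms,
\begin{equation*}
\lambda/2<2h\ell\log\Lambda\le880\,\kappa^2s\log(K\lambda).\qedhere
\end{equation*}
\end{proof}

\begin{theorem}[Lower Bound for Fast Subspace Embeddings]\label{thm:main}
Assume \eqref{eq:range}, and let $a,K\ge1$. Let $\bC$ be a random linear circuit that applies a $(k,\kappa,\delta)$-embedding $\bS$ with at most $Kk$ rows. Suppose that for all $A\in\R^{n\times k}$,
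\begin{equation*}
\E_{\bC}[\work(\bC,A)]\le a\cdot\nnz(A)+Kk^2.
\end{equation*}
Then
\begin{equation*}
a\ge\frac{\log(k/\delta)}{3\cdot10^5\,\kappa^2\log\big(K\log(k/\delta)\big)}.
\end{equation*}
\end{theorem}
\begin{proof}
If $Kk>n$, then $K>k/\delta$ and the right-hand side is less than $1$. Otherwise, let $\tau=Kk/n$, so that $\E[\nnz(\bA_\tau)]=Kk^2$. The expectation of $\work(\bC,\bA_\tau)$ over both $\bC$ and $\bA_\tau$ is at most $2aKk^2$. By Markov's inequality, with probability $\ge3/4$ over $\bC$, its expectation over $\bA_\tau$ is at most $8aKk^2$. By Lemma~\ref{lma:reliable}, some outcome of $\bC$ has this property and applies a reliable matrix $S$. Lemma~\ref{lma:circuit} shows that $S$ has a $(17aKk^2,16a)$-dictionary, and Lemma~\ref{lma:core} completes the proof.
\end{proof}

Theorem~\ref{thm:intro-main} is the case $\delta=1/10$, $\kappa=O(1)$ and $K=k^\gamma\ge\log k$.

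\section{Applications}

\subsection{The Optimal Trade-Off}
\begin{corollary}\label{cor:tight}
Assume \eqref{eq:range}, fix a constant $\kappa\ge4$, and let $K\ge C\lambda^{10}$ for a large enough absolute constant $C$. Consider random linear circuits that apply a $(k,\kappa,\delta)$-embedding with at most $Kk$ rows and have expected work at most $a\cdot\nnz(A)+Kk^2$. The best possible $a\ge1$ is $\Theta(1+\lambda/\log K)$, and this order is attained with $O(k)$ rows.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:main}, as $\log(K\lambda)=O(\log K)$. For the upper bound, apply the first embedding of Lemma~\ref{lma:known} with $B=\sqrt K$, and then an independent copy of the second. The product is a $(k,4,\delta)$-embedding with $O(k)$ rows. The first stage has work $O(1+\lambda/\log K)\cdot\nnz(A)$, and the second has work $O(\sqrt K\lambda^5k^2)\le Kk^2$.
\end{proof}

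\subsection{Free Post-Processing and Streaming}
The proof of Lemma~\ref{lma:core} does not use the cost of combining the dictionary vectors. So we may give that stage away for free.

\begin{corollary}\label{cor:two-stage}
Assume \eqref{eq:range}, let $a,K\ge1$, and let $\bS$ be a $(k,\kappa,\delta)$-embedding. Inequality \eqref{eq:bound} holds in each of the following cases.
\begin{enumerate}
\item $\bS A$ is a linear function of at most $Kk^2$ linear forms in $A$, and each entry of $A$ appears in at most $a$ of these forms. The forms and the function may depend on $\bS$.
\item $\bS=\bS_2\bS_1$, where $\bS_1$ has at most $Kk$ rows and at most $a$ nonzero entries per column. The joint distribution of $\bS_1$ and $\bS_2$ is arbitrary.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first case, every outcome of $\bS$ has a $(Kk^2,a)$-dictionary, so Lemmas~\ref{lma:reliable} and~\ref{lma:core} apply. The second case reduces to the first, with the entries of $\bS_1A$ as the linear forms.
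\end{proof}

The first case describes a nonadaptive turnstile algorithm that stores $Kk^2$ linear counters, changes $a$ of them per update, and obtains its embedding by linear decoding. For constant distortion and $k^2\log^{O(1)}k$ counters, it must change $\Omega(\log k/\log\log k)$ counters per update.

\subsection{Rigidity of Hadamard Matrices}
A Hadamard matrix is a matrix $H\in\{\pm1\}^{N\times N}$ with $H\T H=NI$.

\begin{theorem}\label{thm:rigidity}
There are absolute constants $c,C>0$ with the following property. Let $H$ be an $N\times N$ Hadamard matrix and let $\log^3N\le r\le N/C$. If $E$ is a real matrix and $H-E$ has rank at most $r$, then
\begin{equation*}
\nnz(E)\ge c\cdot\frac{N^2}{r}\cdot\frac{\log(N/r)}{\log\log(N/r)}.
\end{equation*}
\end{theorem}
\begin{proof}
Restrict $H$ and $E$ to a uniformly random set of $d=32r$ columns. Let $z_j\in\R^d$ be the $j$-th restricted row of $H$ divided by $\sqrt d$. Hoeffding's inequality for sampling without replacement \cite{Hoeffding63} gives $\Pr[|\ip{z_i}{z_j}|>\eta]\le2e^{-d\eta^2/2}$ for $i\ne j$. Take $\eta=\sqrt{6\log(N)/d}\le1/(2\log N)$. By a union bound and Markov's inequality, we can fix the columns so that $|\ip{z_i}{z_j}|\le\eta$ for all $i\ne j$, and the restriction of $E$ has at most $2d\cdot\nnz(E)/N$ nonzero entries.

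Let $s=\lceil4d\cdot\nnz(E)/N^2\rceil\ge1$. Let $\Omega$ be the set of rows in which the restriction of $E$ has at most $s$ nonzero entries, so that $|\Omega|\ge N/2$. We claim that
\begin{equation}\label{eq:rigid}
s=\Omega\big(\log(N/r)/\log\log(N/r)\big).
\end{equation}
We may assume that $s\le\log(N)/20$, and hence that $\eta\le1/(40s)$.

The columns of $H$ are orthogonal, so $\E_{j\in\Omega}[z_j\T{z_j}]\preceq(2/d)I$. Let $W$ be the row space of the restriction of $H-E$. For $j\in\Omega$, the vector $z_j$ lies in the sum of $W$ and the span of at most $s$ standard basis vectors. Thus Theorem~\ref{thm:structure} applies with $D=16r$ and $M=32r$. It gives at most $16r(2(6s)^{10})^s$ unit vectors, such that at least $N/(28s^2)$ of the $z_j$ have squared inner product $\ge1/(20s)$ with one of them.

Suppose $t$ of the $z_j$ have this property for the same unit vector. The largest eigenvalue of their Gram matrix is at least $t/(20s)$ and at most $1+t\eta$. So $t\le40s$, and
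\begin{equation*}
\frac N{28s^2}\le40s\cdot16r\big(2(6s)^{10}\big)^s.
\end{equation*}
Hence $\log(N/r)=O(s\log(2s))$, which proves \eqref{eq:rigid}. For $C$ large enough, \eqref{eq:rigid} forces $s\ge2$. Then $s\le8d\cdot\nnz(E)/N^2$, and the theorem follows.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lma:bins}}\label{apx:bins}
\begin{proof}
Represent the balls by independent uniform points of $[0,1]$, and the bins by disjoint intervals of total length at least $\beta$. Let $p=\beta/(2\Phi k)$. Cut each bin into pieces of length $p$, discarding a remainder shorter than $p$. The discarded length is at most $\beta/2$, so at least $\Phi k\ge k$ pieces remain. As $kp\le1/2$, a given piece receives at least $\ell$ balls with probability at least
\begin{equation*}
\binom k\ell p^\ell(1-p)^{k}\ge\frac12\Big(\frac{kp}{\ell}\Big)^\ell=\frac12\Big(\frac{\beta}{2\Phi\ell}\Big)^\ell=:\rho.
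\end{equation*}
The numbers of balls in disjoint pieces are negatively associated \cite{DR98}. In particular, the probability that all of them are below $\ell$ is at most the product of the individual probabilities, which is at most $(1-\rho)^k\le e^{-k\rho}$. Each piece lies inside one bin, and the lemma follows.
\end{proof}

\end{document}
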